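\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newcommand{\Ext}{\bigwedge\nolimits}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Rop}{\mathfrak{R}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollary*}{Corollary}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title[Sphere theorems in high dimensions]{Sphere theorems and Tachibana-type rigidity in high dimensions}
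\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C21, 53C24, 58E20}

\begin{document}

\begin{abstract}
We prove sphere theorems with pinching constants that tend to zero as the dimension grows. For example, a closed simply connected $n$-manifold with $\sec \geq 1$ is homeomorphic to the sphere if the eigenvalues of its curvature operator have absolute value at most $\frac{1}{4}\sqrt{n}$. If in addition the curvature tensor is harmonic, then the metric is round.

We also show that $(n-p)$-positivity of the curvature operator, with an explicit margin, forces the homotopy groups $\pi_2, \ldots, \pi_p$ to vanish. The main tool is an index estimate for minimal two-spheres which requires no sign on the isotropic curvature.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with curvature conditions that characterize the sphere. The model result is the theorem of Berger \cite{Berger} and Klingenberg \cite{Klingenberg}, by which closed, simply connected, strictly $\frac14$-pinched manifolds are homeomorphic to spheres. Micallef-Moore \cite{MM} reached the same conclusion for positive isotropic curvature, and Brendle-Schoen \cite{BS} proved that pointwise strictly $\frac14$-pinched manifolds are diffeomorphic to space forms. Abresch-Meyer \cite{AM} and Petersen-Tao \cite{PT} obtained results slightly below $\frac14$.

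These theorems have rigid counterparts. Tachibana \cite{Tachibana} showed that a closed manifold with positive curvature operator and harmonic curvature tensor has constant curvature. Brendle \cite{Brendle} proved this for Einstein manifolds with positive isotropic curvature.

Our first theorem measures pinching in a different way. We compare the smallest sectional curvature $\sec_{\min}$ at a point with the size of the curvature endomorphisms $R(X,Y) \in \mathfrak{so}(TM)$ at that point. Let $\| \cdot \|_2$ denote the Hilbert-Schmidt norm and $\| \cdot \|_1$ the trace norm of an endomorphism, and set
\begin{align*}
\| R \|_q = \max \lbrace \| R(X,Y) \|_q \ \vert \ X, Y \text{ orthonormal} \rbrace \ \text{ for } \ q=1,2.
\end{align*}

\begin{maintheorem}
\label{MainSec}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n \geq 4$ with positive sectional curvature. Suppose that one of the following conditions holds on all of $M$:
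\begin{enumerate}
\item $\| R \|_2 \leq \sqrt{\frac{n}{8}} \cdot \sec_{\min}$,
\item $\| R \|_1 \leq \frac{n}{144} \cdot \sec_{\min}$.
\end{enumerate}
Then the universal cover of $M$ is homeomorphic to $S^n$.
\end{maintheorem}

In both conditions the order in $n$ is optimal, since complex projective space with $\sec_{\min}=1$ has $\|R\|_2 = 2\sqrt{n+6}$ and $\|R\|_1 = 2n+4$.

Let $\Rop$ denote the curvature operator and $\| \Rop \|$ its operator norm. As $\|R\|_2 \leq \sqrt{2}\, \| \Rop \|$, we obtain

\begin{corollary*}
A closed simply connected Riemannian manifold of dimension $n$ with $\sec \geq 1$ and $\| \Rop \| \leq \frac{1}{4} \sqrt{n}$ is homeomorphic to $S^n$.
\end{corollary*}

Thus any fixed bounds $\sec \geq \delta > 0$ and $\| \Rop \| \leq 1$ force a closed simply connected manifold to be a sphere as soon as $n \geq 16/\delta^2$. The corresponding Tachibana-type theorem holds with the same constant.

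\begin{maintheorem}
\label{MainRigidity}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n \geq 4$ with harmonic curvature tensor and positive sectional curvature.

If $\| R \|_2 \leq \sqrt{\frac{n}{8}} \cdot \sec_{\min}$, then $(M,g)$ has constant sectional curvature.
\end{maintheorem}

Our method also tolerates negative sectional curvature. Let $\lambda_1 \leq \ldots \leq \lambda_{\binom{n}{2}}$ be the eigenvalues of $\Rop$. The curvature operator is called $k$-positive if $\lambda_1 + \ldots + \lambda_k > 0$. B\"ohm-Wilking \cite{BW} proved that closed manifolds with $2$-positive curvature operators are diffeomorphic to space forms. For $k \geq 3$ the condition no longer implies positive isotropic curvature, and it has mainly been studied with the Bochner technique.

In particular, Petersen-Wink \cite{PW21} showed that $(n-p)$-positivity implies $b_1 = \ldots = b_p = 0$ for $p \leq \frac{n}{2}$, so that orientable manifolds with $\ceil{\frac{n}{2}}$-positive curvature operators are real homology spheres. Wink \cite{Wink} recently enlarged this range. In \cite{PW22}, Petersen-Wink classified manifolds with $\floor{\frac{n-1}{2}}$-nonnegative curvature operators under the assumption that the Weyl tensor is divergence free, and Li-Petersen \cite{LP} reached $\frac{2(n-1)}{3}$-nonnegativity for Einstein metrics.

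Without an equation for the metric these results only control real cohomology, and it is natural to ask whether torsion can occur, cf. \cite{PW21}. We show that it cannot, provided the eigenvalue sum is positive by a definite amount.

\begin{maintheorem}
\label{MainHomotopy}
Let $(M,g)$ be a closed $n$-dimensional Riemannian manifold and $2 \leq p \leq n-2$. If
\begin{align*}
\lambda_1 + \ldots + \lambda_{n-p} > 100 \, \| R \|_1,
\end{align*}
then $\pi_2(M) = \ldots = \pi_p(M) = 0$.

In particular, if $\lambda_1 + \ldots + \lambda_{\ceil{\frac{n}{2}}} > 100 \, \| R \|_1$, then the universal cover of $M$ is homeomorphic to $S^n$.
\end{maintheorem}

The margin can also be expressed through the eigenvalues alone. In this case we may even use twice as many of them.

\begin{maintheorem}
\label{MainOperator}
Let $(M,g)$ be a closed simply connected Riemannian manifold of dimension $n \geq 4$. If
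\begin{align*}
\frac{\lambda_1 + \ldots + \lambda_n}{n} > \frac{5}{\sqrt{n}} \, \| \Rop \|,
\end{align*}
then $M$ is homeomorphic to $S^n$.
\end{maintheorem}

All curvature assumptions are pointwise and scale invariant. In high dimensions they imply neither positive isotropic curvature nor $k$-positivity for any fixed $k$, see example \ref{ExampleNotPIC}. We have not optimized the constants, and the assumptions are void in low dimensions. For instance, Theorem \ref{MainSec}(a) requires $n \geq 16$. We also emphasize that we do not remove the margin in Theorem \ref{MainHomotopy}. Whether $\ceil{\frac{n}{2}}$-positivity alone excludes torsion in the simply connected case is not decided here. \vspace{2mm}

The proofs of Theorems \ref{MainSec}, \ref{MainHomotopy} and \ref{MainOperator} follow the strategy of Micallef-Moore \cite{MM}: homotopy groups vanish if all harmonic two-spheres $f \colon S^2 \to M$ have large index. Micallef-Moore test the second variation with holomorphic sections of $f^*TM \otimes \C$. To take advantage of a {\em sum} of curvatures one needs test sections which are pointwise orthonormal, and holomorphic sections can be arbitrarily far from that.

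We therefore work on a domain $\Omega \subset S^2$ and use the unitary part of a holomorphic frame which is unitary along $\partial \Omega$. This gauge goes back to the factorization theorem of Wiener-Masani and to Donaldson \cite{Donaldson}, and the Bochner formula that controls it is of the kind used by Uhlenbeck-Yau \cite{UY} and Simpson \cite{Simpson}. The key point is the choice of $\Omega$. We take a suitable superlevel set of the logarithmic potential of the curvature. The resulting estimate is conformally invariant, independent of the rank, and needs no bound on the area of $f$. \vspace{2mm}

Section \ref{SectionPreliminaries} collects facts about curvature tensors and harmonic two-spheres. Section \ref{SectionBundles} proves the index estimate for Hermitian bundles over $S^2$. In section \ref{SectionSphere} we deduce Theorems \ref{MainSec}, \ref{MainHomotopy} and \ref{MainOperator}. Section \ref{SectionHarmonic} contains the proof of Theorem \ref{MainRigidity}, which is independent of sections \ref{SectionBundles} and \ref{SectionSphere}.

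\section{Preliminaries}
\label{SectionPreliminaries}

All manifolds are assumed to be connected.

\subsection{Curvature tensors}
For a self-adjoint operator $H$ on a Euclidean or Hermitian space of dimension $N$ and a real number $0 \leq t \leq N$ set
\begin{align*}
\sigma_t(H) = \min \lbrace \tr(HS) \ \vert \ 0 \leq S \leq \id, \ \tr S = t \rbrace.
\end{align*}
For integers $t$ this is the sum of the lowest $t$ eigenvalues, and in between it is affine in $t$. In particular, it does not change under complexification. Since $t \mapsto \sigma_t(H)$ is convex and vanishes at $t=0$,
\begin{align}
\label{Monotone}
\sigma_t(H) \geq \sigma_s(H) \ \text{ whenever } \ 0 < s \leq t \ \text{ and } \ \sigma_s(H) \geq 0.
\end{align}

Let $\Rm$ be an algebraic curvature tensor on an $n$-dimensional Euclidean space $(V,g)$. If $e_1, \ldots, e_n$ is an orthonormal basis, we declare $\lbrace e_i \wedge e_j \rbrace_{i<j}$ to be orthonormal. The curvature operator is given by $g(\Rop(X \wedge Y), Z \wedge Z') = \Rm(X,Y,Z,Z')$, with the sign for which the unit sphere has $\Rop = \id$. Thus $\| R(X,Y) \|_2 = \sqrt{2}\, | \Rop(X \wedge Y) |$.

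\begin{proposition}
\label{Norms}
Every algebraic curvature tensor satisfies
\begin{align*}
\|R\|_2 \leq \sqrt{2} \, \| \Rop \| \ \text{ and } \ 2 \, \| \Rop \| \leq \|R\|_1 \leq \sqrt{n} \, \|R\|_2.
\end{align*}
\end{proposition}
\begin{proof}
The first inequality is clear and the last one is Cauchy-Schwarz. Suppose that $\Rop(\Xi) = \lambda \Xi$ with $\Xi \neq 0$, and write $\Xi = \sum a_i \, e_{2i-1} \wedge e_{2i}$ in a suitable orthonormal basis. As an endomorphism, $\Xi$ has trace norm $2 \sum |a_i|$. Hence $2 |\lambda| \sum |a_i| = \| \Rop(\Xi) \|_1 \leq \|R\|_1 \sum |a_i|$.
\end{proof}

For a plane $P \subset V$ with orthonormal basis $X, Y$ define the self-adjoint operator $J_P \colon V \to V$ by
\begin{align*}
g(J_P Z, Z) = \Rm(X,Z,X,Z) + \Rm(Y,Z,Y,Z).
\end{align*}
Both $J_P$ and $\| R(X,Y) \|_q$ depend only on $P$.

\begin{proposition}
\label{JacobiBounds}
Let $P \subset V$ be a plane and $0 < t \leq n$.
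\begin{enumerate}
\item If $\sec \geq \kappa \geq 0$, then $\sigma_t(J_P) \geq (2t-2) \kappa$.
\item If $0 < s \leq 2t-3$ and $\sigma_s(\Rop) \geq 0$, then $\sigma_t(J_P) \geq \sigma_s(\Rop) - \| \Rop \|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) follows from $J_P \geq \kappa (2 \id - \Pi_P)$, where $\Pi_P$ is the orthogonal projection onto $P$.

For (b), let $0 \leq S \leq \id$ with $\tr S = t$. With $E_X(Z) = X \wedge Z$ we have $\tr(J_P S) = \tr(\Rop T)$ for $T = E_X S E_X^* + E_Y S E_Y^*$. Note that
\begin{align*}
\tr T = 2t - g(SX,X) - g(SY,Y) \geq 2t-2.
\end{align*}
Furthermore, $0 \leq T \leq E_X E_X^* + E_Y E_Y^*$. The right hand side has the eigenvalue $2$ on $X \wedge Y$ and all its other eigenvalues are $0$ or $1$. Thus $T \leq 2 \id$ has at most one eigenvalue greater than $1$. It follows that $T = T_0 + T_1$, where $0 \leq T_0 \leq \id$, $T_1 \geq 0$ and $\tr T_1 \leq 1$. Since $\tr T_0 \geq 2t-3 \geq s$, inequality \eqref{Monotone} gives $\tr(\Rop T_0) \geq \sigma_s(\Rop)$. Finally, $\tr(\Rop T_1) \geq - \| \Rop \|$.
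\end{proof}

\subsection{Harmonic two-spheres}
We identify $S^2 = \C \cup \lbrace \infty \rbrace$ and use the coordinate $z = x_1 + \ii \, x_2$. Integrals, gradients and $\Delta = \partial_1^2 + \partial_2^2$ on $\C$ refer to the Euclidean metric.

A nonconstant harmonic map $f \colon S^2 \to (M,g)$ is a conformal branched immersion. Since $\partial f / \partial z$ is a holomorphic section of $f^*TM \otimes \C$, the tangent planes $P$ of $f$ extend smoothly across the branch points, see \cite{MM}. The index of $f$ is the index of the quadratic form
\begin{align}
\label{IndexForm}
I(Z) = \int_{\C} | \nabla_1 Z |^2 + | \nabla_2 Z |^2 - | \partial_1 f |^2 \, g(J_P Z, Z)
\end{align}
on sections of $f^*TM$. It agrees with the complex index of the Hermitian extension of $I$ to $f^*TM \otimes \C$. By approximation, Lipschitz sections are admissible.

\begin{theorem}[Micallef-Moore \cite{MM}]
\label{MicallefMoore}
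Let $(M,g)$ be a closed Riemannian manifold with $\pi_i(M) \neq 0$ for some $i \geq 2$. Then there is a nonconstant harmonic map $S^2 \to M$ of index at most $i-2$.
\end{theorem}

\section{Hermitian bundles over the two-sphere}
\label{SectionBundles}

Let $E \to S^2$ be a Hermitian vector bundle of rank $n$ with a unitary connection $\nabla$. Over $\C$ its curvature is $F = [\nabla_1, \nabla_2]$. Let $J \, dx_1 \wedge dx_2$ be a smooth two-form on $S^2$ with values in the Hermitian endomorphisms of $E$, and consider
\begin{align*}
I(Z) = \int_{\C} | \nabla Z |^2 - \langle JZ, Z \rangle.
\end{align*}
Throughout this section, $\mu \, dx_1 \wedge dx_2$ is a smooth nonnegative two-form on $S^2$ which does not vanish identically. Our aim is to prove

\begin{theorem}
\label{IndexTheorem}
Let $1 \leq k \leq n$ be an integer. Suppose that one of the following conditions holds on all of $\C$:
\begin{enumerate}
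\item $\|F\|_2 \leq \mu$ and $\sigma_k(J) \geq 4 \sqrt{k} \, \mu$,
\item $\|F\|_1 \leq \mu$ and $\sigma_{5k/8}(J) \geq 90 \, \mu$.
\end{enumerate}
Then $I$ has index at least $n-k+1$.
\end{theorem}

We first choose the domain on which the test sections will be supported.

\begin{lemma}
\label{Domain}
For every $A>0$ there are a domain $\Omega \subset \C$, whose closure is a finite disjoint union of smooth closed discs, a function $w \in C^{\infty}(\overline{\Omega})$ with
\begin{align*}
- \Delta w = \mu, \quad w>0 \ \text{ in } \Omega, \quad w=0 \ \text{ on } \partial \Omega,
\end{align*}
and a constant $m_0>0$, such that $m(t) = \int_{\lbrace w > t \rbrace} \mu$ satisfies
\begin{align}
\label{MassBounds}
m(t) \leq m_0 \, e^{1-t/A} \ \text{ for } \ t \geq 0 \quad \text{ and } \quad m(t) \geq 0.99 \, m_0 \ \text{ for } \ 0 \leq t \leq A.
\end{align}
Moreover, if $h$ is bounded and measurable and $H$ is locally Lipschitz with $H(0)=0$, then
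\begin{align}
\label{Coarea}
\int_{\Omega} h(w) | \nabla w |^2 = \int_0^{\infty} h(t) m(t) \, dt \ \text{ and } \ \int_{\Omega} H(w) \mu = \int_0^{\infty} H'(t) m(t) \, dt.
\end{align}
\end{lemma}
\begin{proof}
Since $\mu = O(|z|^{-4})$, the potential
\begin{align*}
v(z) = - \frac{1}{2 \pi} \int_{\C} \log |z - \zeta| \, \mu(\zeta)
\end{align*}
is smooth, solves $- \Delta v = \mu$ and tends to $- \infty$ as $|z| \to \infty$. The function $m_v(t) = \int_{\lbrace v>t \rbrace} \mu$ is bounded and nonincreasing. It vanishes for large $t$, but not identically. Therefore
\begin{align*}
0 < s = \sup_{t \in \R} m_v(t) e^{t/A} < \infty.
\end{align*}
Choose $t_0$ with $m_v(t_0) e^{t_0/A} > 0.99 \, s$. This inequality persists if $t_0$ is decreased slightly, so by Sard's theorem we may assume that $t_0 - A$ is a regular value of $v$. Set
\begin{align*}
w = v - t_0 + A, \quad \Omega = \lbrace w > 0 \rbrace, \quad m_0 = s \, e^{-t_0/A}.
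\end{align*}
Then \eqref{MassBounds} holds and $\Omega$ is bounded with smooth boundary. If a component of $\Omega$ had an inner boundary curve, then the superharmonic function $w$ would vanish on this curve and be negative just inside it. This contradicts the minimum principle. Thus all components are discs.

For regular values $t > 0$ the divergence theorem shows that $\int_{\lbrace w=t \rbrace} | \nabla w | = m(t)$. Hence the identities \eqref{Coarea} follow from the coarea formula and Fubini's theorem, respectively.
\end{proof}

We regard frames of $E$ as linear maps $\C^n \to E$. From now on $| \cdot |$ denotes the Hilbert-Schmidt norm of such maps and of matrices.

\begin{lemma}
\label{Frame}
On $\overline{\Omega}$ there are a smooth unitary frame $U$ and a smooth function $u$ with values in the Hermitian matrices such that $u=0$ on $\partial \Omega$ and $(\nabla_1 + \ii \, \nabla_2)(Ue^u) = 0$.
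\end{lemma}
\begin{proof}
The operator $\nabla_1 + \ii \, \nabla_2$ defines a holomorphic structure on $E$, and every holomorphic bundle over $\C$ has a holomorphic frame $s_0$. Identify a component of $\overline{\Omega}$ with the closed unit disc by a Riemann map, which is a diffeomorphism up to the boundary.

By \cite[Theorem 8.1.1]{PS}, every smooth loop in $GL(n,\C)$ is a product $\gamma_u \gamma_+$ of smooth loops, where $\gamma_u$ is unitary and $\gamma_+$ extends to a holomorphic map from the disc to $GL(n,\C)$. Apply this to the boundary values of $(s_0^* s_0)^{1/2}$. Then $s_0^* s_0 = \gamma_+^* \gamma_+$ on the boundary, so the holomorphic frame $s = s_0 \gamma_+^{-1}$ is unitary there. Set $u = \frac12 \log (s^*s)$ and $U = s e^{-u}$.
\end{proof}

Write $\nabla_{\alpha} U = U a_{\alpha}$ with skew-Hermitian matrices $a_1, a_2$, and set
\begin{align*}
b = a_1 + \ii \, a_2, \quad D = \partial_1 + \ii \, \partial_2, \quad \overline{D} = \partial_1 - \ii \, \partial_2.
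\end{align*}
Notice that $|b|^2 = |a_1|^2 + |a_2|^2 = | \nabla U |^2$. In the frame $U$ we have $F = \partial_1 a_2 - \partial_2 a_1 + [a_1,a_2]$, that is,
\begin{align}
\label{CurvatureInFrame}
\ii \, F = \frac12 \left( \overline{D} b + (\overline{D} b)^* \right) + \frac12 [b,b^*].
\end{align}
At a given point let $u_1, \ldots, u_n$ denote the eigenvalues of $u$ and set $\delta_{ij} = u_i - u_j$. Matrix entries refer to a corresponding unitary eigenbasis. Quotients are extended by continuity to $\delta_{ij}=0$.

For a smooth function $h \colon \R \to \R$ with values $h_i = h(u_i)$, the chain rule for matrix functions reads $(D h(u))_{ij} = \frac{h_i - h_j}{\delta_{ij}} (Du)_{ij}$. Lemma \ref{Frame} says that $De^u = - b e^u$, and thus
\begin{align}
\label{ChainRule}
(D h(u))_{ij} = - \frac{h_i - h_j}{e^{\delta_{ij}} - 1} \, b_{ij}.
\end{align}

\begin{proposition}
\label{BochnerFrame}
If $\varphi \colon \R \to \R$ is smooth and $h = \varphi'$, then $D \tr \varphi(u) = - \tr ( h(u) b )$ and
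\begin{align*}
\Delta \tr \varphi(u) = \sum_{i,j} \frac{h_i - h_j}{2} \coth \left( \frac{\delta_{ij}}{2} \right) |b_{ij}|^2 - \tr \left( h(u) \ii \, F \right).
\end{align*}
\end{proposition}
\begin{proof}
The first claim follows from $(Du)_{ii} = - b_{ii}$. Since $\Delta = \overline{D} D$ and $\overline{D} h(u) = (D h(u))^*$, equation \eqref{ChainRule} yields
\begin{align*}
\Delta \tr \varphi(u) = \sum_{i,j} \frac{h_i - h_j}{e^{\delta_{ij}} - 1} |b_{ij}|^2 - \operatorname{Re} \tr \left( h(u) \overline{D} b \right).
\end{align*}
On the other hand, \eqref{CurvatureInFrame} implies
\begin{align*}
\tr \left( h(u) \ii \, F \right) = \operatorname{Re} \tr \left( h(u) \overline{D} b \right) + \frac12 \sum_{i,j} (h_i - h_j) |b_{ij}|^2.
\end{align*}
It remains to observe that $\frac{1}{e^{\delta}-1} + \frac12 = \frac12 \coth \frac{\delta}{2}$.
\end{proof}

If the curvature is controlled in the Hilbert-Schmidt norm, we can use the frame $U$ itself.

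\begin{proposition}
\label{HSEstimate}
Suppose that $\|F\|_2 \leq \mu$. Let $A = \sqrt{k}$ and $\psi = \min \lbrace w, A \rbrace$. Then
\begin{align*}
\int_{\Omega} k | \nabla \psi |^2 + \psi^2 | \nabla U |^2 < 4 \sqrt{k} \int_{\Omega} \psi^2 \mu.
\end{align*}
\end{proposition}
\begin{proof}
Apply proposition \ref{BochnerFrame} to $\varphi(t) = \frac12 t^2$. As $x \coth x \geq 1$, we obtain
\begin{align}
\label{QuadraticBochner}
\left| \nabla \tfrac12 |u|^2 \right| \leq |u| |b| \ \text{ and } \ \Delta \tfrac12 |u|^2 \geq |b|^2 - \mu |u|.
\end{align}
For $\varepsilon>0$ the function $r = \sqrt{|u|^2 + \varepsilon^2}$ therefore satisfies
\begin{align*}
\Delta r \geq \frac{|b|^2 - \mu |u|}{r} - \frac{|u|^2 |b|^2}{r^3} \geq - \mu = \Delta w.
\end{align*}
The maximum principle gives $r \leq w + \varepsilon$, and hence $|u| \leq w$.

Let $\zeta \colon [0,\infty) \to [0,1]$ be smooth and nonincreasing with $\zeta = 0$ on $[A,\infty)$. Integration by parts yields
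\begin{align*}
- \int_{\Omega} w \zeta(w) \langle \nabla w, \nabla |u|^2 \rangle = \int_{\Omega} |u|^2 \left( (\zeta(w) + w \zeta'(w)) | \nabla w |^2 - w \zeta(w) \mu \right) \leq \int_{\lbrace w<A \rbrace} w^2 | \nabla w |^2.
\end{align*}
As $\zeta$ increases to the characteristic function of $[0,A)$, the left hand side converges to $- \frac12 \int \langle \nabla \psi^2, \nabla |u|^2 \rangle = \int \psi^2 \Delta \frac12 |u|^2$. Thus \eqref{QuadraticBochner} and \eqref{Coarea} imply
\begin{align*}
\int_{\Omega} \psi^2 | \nabla U |^2 \leq \int_{\lbrace w<A \rbrace} w^2 | \nabla w |^2 + \int_{\Omega} w \psi^2 \mu = \int_0^A 4 t^2 m(t) \, dt + A^2 \int_A^{\infty} m(t) \, dt.
\end{align*}
Moreover, $\int | \nabla \psi |^2 = \int_0^A m(t) \, dt$ and $\int \psi^2 \mu = \int_0^A 2t \, m(t) \, dt$. With $q(s) = 1 - 8s + 4s^2$ it follows that
\begin{align*}
\frac{1}{A^3} \int_{\Omega} \left( A^2 | \nabla \psi |^2 + \psi^2 | \nabla U |^2 - 4 A \psi^2 \mu \right) \leq \int_0^1 q(s) m(As) \, ds + \int_1^{\infty} m(As) \, ds.
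\end{align*}
On $[0,1]$ we have $q \leq 1$, and $q<0$ for $s \geq \frac17$. Thus the positive part of $q$ has integral at most $\frac17$. Its negative part has integral at least $- \int_0^1 q = \frac53$. Due to \eqref{MassBounds}, the right hand side is at most
\begin{align*}
\left( \frac{e}{7} - 0.99 \cdot \frac53 + 1 \right) m_0 < 0
\end{align*}
and the claim follows.
\end{proof}

If only the trace norm of the curvature is controlled, we damp the frame in those directions in which $u$ is large. The next proposition shows that there are few of them.

\begin{proposition}
\label{TraceEstimate}
Suppose that $\|F\|_1 \leq \mu$. Let $A = \frac{k}{16}$ and
\begin{align*}
\Phi = U (\cosh u)^{-1}, \quad \psi = \max \left\lbrace 0, \min \left\lbrace \frac{w}{A}, \, 1, \, 3 - \frac{w}{A} \right\rbrace \right\rbrace.
\end{align*}
Then $\Phi^* \Phi \leq \id$, and $\tr (\id - \Phi^* \Phi) \leq \frac{3k}{8}$ on the support of $\psi$. Moreover,
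\begin{align*}
\int_{\Omega} \left( \sqrt{k} \, | \nabla \psi | + \psi | \nabla \Phi | \right)^2 < 90 \int_{\Omega} \psi^2 \mu.
\end{align*}
\end{proposition}
\begin{proof}
Set $\chi = 1/\cosh$, $\chi_i = \chi(u_i)$ and
\begin{align*}
r = \tr \log \cosh u, \quad \nu = \sum_{i,j} \chi_i \chi_j \cosh^2 \left( \frac{\delta_{ij}}{2} \right) |b_{ij}|^2.
\end{align*}
Since $\tanh u_i - \tanh u_j = \chi_i \chi_j \sinh \delta_{ij}$ and $| \tanh | \leq 1$, proposition \ref{BochnerFrame} shows that $\Delta r \geq \nu - \mu$. In particular, $0 \leq r \leq w$ by the maximum principle. Both $r$ and $w$ vanish on $\partial \Omega$, so Green's identity gives
\begin{align}
\label{NuEstimate}
\int_{\Omega} w \nu \leq \int_{\Omega} w (\Delta r + \mu) = \int_{\Omega} (w-r) \mu \leq \int_0^{\infty} m(t) \, dt \leq e A m_0.
\end{align}
Clearly $\Phi^* \Phi = \chi(u)^2 \leq \id$. Using $1 - x \leq - \log x$ we find $\tr ( \id - \Phi^* \Phi ) \leq 2r \leq 2w$, which is at most $6A = \frac{3k}{8}$ on the support of $\psi$.

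Next we compute $\nabla \Phi$. Notice that
\begin{align*}
(\nabla_1 + \ii \, \nabla_2) \Phi = U ( D \chi(u) + b \chi(u) ) \ \text{ and } \ (\nabla_1 - \ii \, \nabla_2) \Phi = U ( D \chi(u) - \chi(u) b )^*.
\end{align*}
According to \eqref{ChainRule},
\begin{align*}
( D \chi(u) + b \chi(u) )_{ij} & = \frac{e^{\delta_{ij}} \chi_j - \chi_i}{e^{\delta_{ij}}-1} \, b_{ij} = \chi_i \chi_j \frac{e^{u_i} + e^{u_j}}{2} \, b_{ij}, \\
( D \chi(u) - \chi(u) b )_{ij} & = - \frac{e^{\delta_{ij}} \chi_i - \chi_j}{e^{\delta_{ij}}-1} \, b_{ij} = - \chi_i \chi_j \frac{e^{-u_i} + e^{-u_j}}{2} \, b_{ij}.
\end{align*}
The mean of the squared norms of these two matrices is
\begin{align*}
| \nabla \Phi |^2 = \sum_{i,j} \chi_i^2 \chi_j^2 \cosh(u_i+u_j) \cosh^2 \left( \frac{\delta_{ij}}{2} \right) |b_{ij}|^2 \leq 2 \nu,
\end{align*}
where we used $\cosh(u_i+u_j) \leq 2 \cosh u_i \cosh u_j$. Since $\psi^2 \leq w/A$, inequality \eqref{NuEstimate} implies
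\begin{align*}
\int_{\Omega} \psi^2 | \nabla \Phi |^2 \leq 2 e \, m_0.
\end{align*}
Furthermore, \eqref{MassBounds} and \eqref{Coarea} yield
\begin{align*}
k \int_{\Omega} | \nabla \psi |^2 & = \frac{k}{A} \int_{[0,1] \cup [2,3]} m(As) \, ds \leq 16 \left( e - 1 + e^{-1} - e^{-2} \right) m_0 \leq 32 \, m_0, \\
\int_{\Omega} \psi^2 \mu & = \int_0^1 2s \, m(As) \, ds - \int_2^3 2 (3-s) \, m(As) \, ds \geq \left( 0.99 - 2 e^{-2} \right) m_0.
\end{align*}
The claim follows from Minkowski's inequality and $( \sqrt{32} + \sqrt{2e} )^2 < 64 < 90 \, ( 0.99 - 2e^{-2} )$.
\end{proof}

\textit{Proof} of theorem \ref{IndexTheorem}. In case (a) let $\psi$ be as in proposition \ref{HSEstimate} and set $\Phi = U$. In case (b) let $\psi$ and $\Phi$ be as in proposition \ref{TraceEstimate}. For $\xi \in \C^n$ the section $\psi \Phi \xi$, extended by zero, is Lipschitz on $S^2$. Consider the Hermitian form $Q(\xi) = I(\psi \Phi \xi)$ on $\C^n$.

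Let $\xi_1, \ldots, \xi_k \in \C^n$ be orthonormal and let $\Pi$ be the orthogonal projection onto their span. Then $S = \Phi \Pi \Phi^*$ satisfies $0 \leq S \leq \id$ and
\begin{align*}
\sum_{l=1}^k Q(\xi_l) = \int_{\Omega} | \nabla (\psi \Phi) \Pi |^2 - \psi^2 \tr (JS).
\end{align*}
In case (a) we have $\tr S = k$ and thus $\tr(JS) \geq 4 \sqrt{k} \, \mu$. As $a_1, a_2$ are skew-Hermitian, the mixed term in $| \nabla (\psi U) \Pi |^2$ vanishes, so this quantity is at most $k | \nabla \psi |^2 + \psi^2 | \nabla U |^2$.

In case (b) we have $\tr S \geq k - \tr( \id - \Phi^* \Phi ) \geq \frac{5k}{8}$ on the support of $\psi$. Hence $\tr(JS) \geq 90 \, \mu$ there, due to \eqref{Monotone}. Moreover, $| \nabla (\psi \Phi) \Pi | \leq \sqrt{k} \, | \nabla \psi | + \psi | \nabla \Phi |$.

In both cases propositions \ref{HSEstimate} and \ref{TraceEstimate} show that $\sum_l Q(\xi_l) < 0$. In particular, the sum of the largest $k$ eigenvalues of $Q$ is negative, and $Q$ is negative definite on a subspace of dimension $n-k+1$. On this subspace the map $\xi \mapsto \psi \Phi \xi$ is injective, and $I$ is negative definite on its image. $\hfill \Box$

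\section{Sphere theorems}
\label{SectionSphere}

The topological results of the introduction are special cases of

\begin{theorem}
\label{GeneralVanishing}
Let $(M,g)$ be a closed $n$-dimensional Riemannian manifold and let $2 \leq k \leq n$ be an integer. Suppose that one of the following conditions holds for all tangent planes $P$ with orthonormal basis $X,Y$:
\begin{enumerate}
\item $\sigma_k(J_P) > 4 \sqrt{k} \, \| R(X,Y) \|_2$,
\item $\sigma_{5k/8}(J_P) > 90 \, \| R(X,Y) \|_1$.
\end{enumerate}
Then every nonconstant harmonic two-sphere in $M$ has index at least $n-k+1$, and $\pi_i(M) = 0$ for $2 \leq i \leq n-k+2$.

In particular, if $M$ is simply connected, $n \geq 4$ and $k = \ceil{\frac{n}{2}} + 2$, then $M$ is homeomorphic to $S^n$.
\end{theorem}
\begin{proof}
Let $f \colon S^2 \to M$ be a nonconstant harmonic map. The pullback connection on $E = f^*TM \otimes \C$ satisfies $\| F \|_q = | \partial_1 f |^2 \| R(X,Y) \|_q$, where $X,Y$ is an orthonormal basis of the tangent plane $P$ of $f$. Since $P$ is continuous on $S^2$, in case (a) there is a smooth function $\theta$ on $S^2$ with
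\begin{align*}
\| R(X,Y) \|_2 < \theta < \frac{\sigma_k(J_P)}{4 \sqrt{k}}.
\end{align*}
In case (b) we choose $\theta$ with $\| R(X,Y) \|_1 < \theta < \frac{1}{90} \sigma_{5k/8}(J_P)$. In view of \eqref{IndexForm}, the index estimate follows from theorem \ref{IndexTheorem} with $J = | \partial_1 f |^2 J_P$ and $\mu = | \partial_1 f |^2 \theta$.

If $\pi_i(M) \neq 0$ for some $2 \leq i \leq n-k+2$, then theorem \ref{MicallefMoore} provides a nonconstant harmonic two-sphere of index at most $n-k$, a contradiction.

For $k = \ceil{\frac{n}{2}}+2$ a simply connected $M$ is thus $\floor{\frac{n}{2}}$-connected. By the Hurewicz theorem and Poincar\'e duality it is a homotopy sphere. Hence it is homeomorphic to $S^n$ by the work of Smale \cite{Smale} and Freedman \cite{Freedman}.
\end{proof}

\textit{Proof} of Theorem \ref{MainSec}. By Myers' theorem we may assume that $M$ is simply connected. Let $k = \ceil{\frac{n}{2}}+2$, so that $2k \geq n+4$, and let $\kappa = \sec_{\min}$ at a given point. Note that $(2k-2)^2 = 2k(2k-4)+4 > 2kn$. In case (a), proposition \ref{JacobiBounds}(a) therefore implies
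\begin{align*}
\sigma_k(J_P) \geq (2k-2) \kappa > \sqrt{2kn} \, \kappa \geq 4 \sqrt{k} \, \|R\|_2.
\end{align*}
In case (b) it implies
\begin{align*}
\sigma_{5k/8}(J_P) \geq \left( \frac{5k}{4} - 2 \right) \kappa > \frac{5n}{8} \, \kappa \geq 90 \, \|R\|_1.
\end{align*}
Thus theorem \ref{GeneralVanishing} applies. $\hfill \Box$ \vspace{2mm}

\textit{Proof} of Theorem \ref{MainHomotopy}. Let $k = n-p+2$. Since $k \geq 4$, we have $2 \cdot \frac{5k}{8} - 3 \geq k-2 = n-p$. Propositions \ref{JacobiBounds}(b) and \ref{Norms} show that
\begin{align*}
\sigma_{5k/8}(J_P) \geq \sigma_{n-p}(\Rop) - \| \Rop \| > 100 \, \|R\|_1 - \frac12 \|R\|_1 \geq 90 \, \|R\|_1.
\end{align*}
Hence $\pi_2(M) = \ldots = \pi_p(M) = 0$ due to theorem \ref{GeneralVanishing}. Moreover, $\Ric \geq \sigma_{n-1}(\Rop) > 0$ by \eqref{Monotone}. Thus the universal cover is closed, and for $p = \floor{\frac{n}{2}}$ it is homeomorphic to $S^n$. $\hfill \Box$ \vspace{2mm}

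\textit{Proof} of Theorem \ref{MainOperator}. As $\sigma_n(\Rop) \leq n \| \Rop \|$, the assumption forces $n > 25$. Let $k = \ceil{\frac{n}{2}}+2$. Then $2k-3 \geq n$ and
\begin{align*}
4 \sqrt{2k} \leq 4 \sqrt{n+5} \leq 4 \sqrt{n} + \frac{10}{\sqrt{n}} \leq 5 \sqrt{n} - 1.
\end{align*}
Propositions \ref{JacobiBounds}(b) and \ref{Norms} yield
\begin{align*}
\sigma_k(J_P) \geq \sigma_n(\Rop) - \| \Rop \| > (5 \sqrt{n} - 1) \| \Rop \| \geq 4 \sqrt{k} \, \|R\|_2,
\end{align*}
and theorem \ref{GeneralVanishing} completes the proof. $\hfill \Box$

\begin{example} \normalfont
\label{ExampleNotPIC}
Let $\omega = e_1 \wedge e_2 + e_3 \wedge e_4 \in \Ext^2 \R^n$ and let $K$ be the corresponding skew-adjoint endomorphism. For $c>1$ consider the algebraic curvature operator
\begin{align*}
\Rop(X \wedge Y) = X \wedge Y + c \left( KX \wedge KY + 2 g(X \wedge Y, \omega) \, \omega \right).
\end{align*}
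Its sectional curvatures $1 + 3c \, g(KX,Y)^2$ fill the interval $[1,1+3c]$. Its eigenvalues are $1-c$, $1+c$ and $1+5c$ with multiplicities $2$, $3$ and $1$, and all other eigenvalues equal $1$. The isotropic plane spanned by $e_1 + \ii \, e_2$ and $e_3 + \ii \, e_4$ has curvature $1-c<0$. Moreover, $\|R\|_1 \leq 2+10c$.

For large $n$, the assumptions of Theorems \ref{MainSec}(a) and \ref{MainOperator} hold with $c = \sqrt{n}/30$. Those of Theorem \ref{MainSec}(b), and of Theorem \ref{MainHomotopy} for $p = \floor{\frac{n}{2}}$, hold with $c = n/3000$. In the latter case the sectional curvature pinching is of order $1/n$, and $\Rop$ is not $k$-positive for any $k \leq n/1500$.
\end{example}

\section{Manifolds with harmonic curvature tensors}
\label{SectionHarmonic}

Let $\lbrace \Xi_{\alpha} \rbrace$ be an orthonormal eigenbasis of $\Rop$. The curvature term of the Lichnerowicz Laplacian acts on tensors by
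\begin{align*}
L = \sum\nolimits_{\alpha} \lambda_{\alpha} \, \Xi_{\alpha}^* \Xi_{\alpha},
\end{align*}
where $\Xi_{\alpha} \in \mathfrak{so}(V)$ acts as a derivation, cf. \cite[Section 1]{PW22}. In this section $|T|^2$ denotes the sum of the squares of all components of a tensor $T$.

Suppose that $\Ric = \rho g$, so that $\Rm$ is the sum of the Weyl tensor $W$ and a tensor of constant curvature $\frac{\rho}{n-1}$. We recall the standard formulae $L = \rho$ on vectors and $L = 2(\rho - \Rop)$ on two-forms. On trace-free symmetric tensors,
\begin{align}
\label{LOnSymmetric}
L = 2 ( \beta - \mathring{W} ), \ \text{ where } \ \beta = \frac{n \rho}{n-1} \ \text{ and } \ (\mathring{W}h)_{ik} = \sum_{j,l} W_{ijkl} h_{jl}.
\end{align}
If $h$ has eigenvalues $\eta_i$ and orthonormal eigenvectors $e_i$, then also
\begin{align}
\label{BergerTerm}
g(Lh,h) = 2 \sum_{i<j} \sec(e_i,e_j) (\eta_i - \eta_j)^2.
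\end{align}

\begin{proposition}
\label{WeylTerm}
Let $\Rm$ be an algebraic curvature tensor with $\Ric = \rho g$, $\sec \geq 1$ and $\|R\|_2 \leq \sqrt{\frac{n}{8}}$. Then
\begin{align*}
g(LW,W) \geq n |W|^2.
\end{align*}
\end{proposition}
\begin{proof}
We may assume that $W \neq 0$. Let $L_{ab}$ denote $L$ acting only on the slots $a$ and $b$ of a four-tensor. Every slot belongs to three pairs, and thus $L = \sum_{a<b} L_{ab} - 8 \rho$. The symmetries of $W$ imply
\begin{align*}
g(LW,W) = 2 g(L_{12}W,W) + 4 g(L_{13}W,W) - 8 \rho |W|^2.
\end{align*}
By the Bianchi identity, the part of $W_{ijkl}$ which is skew-symmetric in $i,k$ is $\frac12 W_{ikjl}$. The symmetric part
\begin{align*}
B_{ikjl} = \frac12 \left( W_{ijkl} + W_{kjil} \right)
\end{align*}
hence satisfies $|B|^2 = \frac34 |W|^2$. It represents the operator $\mathring{W}$, so $B = \sum \mu_a \, h_a \otimes h_a$ for an orthonormal basis $\lbrace h_a \rbrace$ of trace-free symmetric tensors. Since $L_{13}$ preserves the decomposition into the symmetric and the skew-symmetric part, we obtain
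\begin{align}
\label{CubicReduction}
\begin{split}
g(LW,W) & = 3 g(L_{12}W,W) + 8 \sum \mu_a^2 (\beta - \mu_a) - 8 \rho |W|^2 \\
& \geq 8 \left( \beta - \frac{\rho}{3} - \| \Rop \| - \tau \right) |B|^2, \ \text{ where } \ \tau = \frac{1}{|B|^2} \sum_{\mu_a>0} \mu_a^3.
\end{split}
\end{align}

Due to \eqref{BergerTerm} we have $g(Lh_a,h_a) \geq 2n$, and \eqref{LOnSymmetric} gives $\mu_a \leq \beta - n$. This alone would only yield $\tau \leq \beta - n$. The Bianchi identity allows us to gain a factor of $\frac23$.

To see this, set $T = \sum_{\mu_a>0} \mu_a^2 \, h_a \otimes h_a$ and $Z = \sum_a \mu_a^2 h_a^2$. Total symmetrization is an orthogonal projection $\Sym$ with $\Sym B = 0$. Therefore
\begin{align}
\label{CauchySchwarz}
\tau |B|^2 = g(B, T - \Sym T) \leq |B| \, | T - \Sym T |.
\end{align}
Since $- \tr(h_a h_b h_a h_b) \leq \tr(h_a^2 h_b^2)$ and $\tr(h_a^2 h_b^2) \geq 0$, we have
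\begin{align*}
| T - \Sym T |^2 & = \frac23 \sum_{\mu_a>0} \mu_a^4 - \frac23 \sum_{\mu_a, \mu_b>0} \mu_a^2 \mu_b^2 \tr(h_a h_b h_a h_b) \leq \frac23 (\beta - n) \tau |B|^2 + \frac23 \tr Z^2.
\end{align*}
For a unit vector $X$ the Bianchi identity shows that
\begin{align*}
g(ZX,X) = | B(X, \cdot, \cdot, \cdot) |^2 = \frac34 | W(X, \cdot, \cdot, \cdot) |^2 \leq \frac34 | \Rm(X, \cdot, \cdot, \cdot) |^2 \leq \frac34 (n-1) \|R\|_2^2 \leq \frac{3n^2}{32}.
\end{align*}
In the first inequality we used that $W$ is trace-free, so that $W(X,\cdot,\cdot,\cdot)$ is orthogonal to $(\Rm - W)(X,\cdot,\cdot,\cdot)$. As $\tr Z = |B|^2$, it follows that $\frac23 \tr Z^2 \leq \frac{n^2}{16} |B|^2$. Hence \eqref{CauchySchwarz} implies $\tau^2 \leq \frac23 (\beta - n) \tau + \frac{n^2}{16}$. Notice that $\beta \geq n$, and thus
\begin{align*}
\tau \leq \frac23 (\beta - n) + \frac{n}{4}.
\end{align*}
Finally, proposition \ref{Norms} gives $\| \Rop \| \leq \frac{n}{2 \sqrt{8}} \leq \frac{n}{4}$. Inserting both estimates into \eqref{CubicReduction} and using $\beta \geq \rho$, we conclude that
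\begin{align*}
g(LW,W) \geq 8 \left( \frac{\beta - \rho}{3} + \frac{n}{6} \right) |B|^2 \geq n |W|^2
\end{align*}
as required.
\end{proof}

\textit{Proof} of Theorem \ref{MainRigidity}. The Ricci tensor is a Codazzi tensor with constant trace. On a closed manifold with positive sectional curvature such a tensor is a constant multiple of the metric, by a theorem of Berger, see \cite[Theorem 16.9]{Besse}. Thus $(M,g)$ is Einstein and $W$ is divergence free. In particular, it satisfies the Bochner formula
\begin{align*}
\Delta \frac12 |W|^2 = | \nabla W |^2 + \frac12 \, g(LW,W),
\end{align*}
see \cite[Section 2]{PW22}. After rescaling at each point, proposition \ref{WeylTerm} shows that $g(LW,W) \geq n \sec_{\min} |W|^2$. Integration yields $W=0$, and hence $(M,g)$ has constant sectional curvature. $\hfill \Box$

\end{document}
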